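\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Gen}{\mathrm{Gen}}

\title{Coding for Secure Transmission beyond the\\
Csisz\'ar--K\"orner Bound, without Obfuscation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polar codes achieve the secrecy capacity of the wiretap channel with low
complexity, but this capacity is zero whenever the eavesdropper is less
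noisy than the receiver. Against a polynomial-time eavesdropper the
barrier can be crossed, so far only by means of program obfuscation. It
is shown here that the hardness of learning parity with low noise is
enough. Under this assumption, every discrete memoryless main channel
has codes of near-linear complexity, at all rates below its Shannon
capacity, that are semantically secure against every discrete
memoryless eavesdropper channel from which the main channel cannot be
obtained by degradation. No code is secure against any other
eavesdropper channel. The codes use no shared key, no feedback and no
knowledge of the eavesdropper channel. Next, block fading wiretap
channels are considered, and the full ergodic capacity of the main
channel is achieved securely. The main step is unconditional: any
failure of degradation can be converted into a random vector that the
receiver confines to a small subspace and the eavesdropper cannot.
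\end{abstract}

\section{Introduction}

The study of information theoretic secrecy began with
Shannon~\cite{Shannon}, and Wyner~\cite{Wyner} showed that channel noise
can take the place of a shared key. Csisz\'ar and K\"orner~\cite{CK}
found the secrecy capacity of every discrete memoryless wiretap channel.
It is positive exactly when the channel of the eavesdropper, Eve, is not
less noisy than that of the receiver, Bob. These results rest on random
codes. Koyluoglu and El Gamal~\cite{KE} sought efficient codes that give
secrecy for arbitrary main and eavesdropper channels, with little
knowledge of Eve. They, and independently Mahdavifar and
Vardy~\cite{MV}, constructed polar codes for degraded binary-input
channels, and~\cite{KE} also gave a key agreement scheme for fading
erasure channels. Later work treated semantic security~\cite{BTV},
general channels~\cite{GB} and finite block lengths~\cite{YSP,LB}.

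None of these guarantees is possible when Eve is less noisy. Yet a less
noisy Eve need not be able to reproduce what Bob sees. Let Bob have a
binary symmetric channel BSC$(p)$ and Eve a binary erasure channel
BEC$(\epsilon)$. Bob's channel is a degraded version of Eve's if and
only if $\epsilon\le 2p$, whereas Eve is less noisy up to
$\epsilon=4p(1-p)$~\cite{Nair}. Ishai, Korb, Lou and Sahai~\cite{IKLS}
discovered that, against a polynomial-time Eve, degradation is the only
obstacle. Their code depends only on the main channel, and it assumes an
ideal form of program obfuscation. Ishai, Jain, Lou, Sahai and
Zhandry~\cite{IJLSZ} replaced this by indistinguishability obfuscation
and an injective pseudorandom generator, for channels with binary input.
Such obfuscation is known from a conjunction of subexponential hardness
assumptions, one of them on bilinear groups~\cite{JLS}. Two questions
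remain. Can arbitrary alphabets be handled under a standard assumption?
Can obfuscation be avoided, even for the BSC and the BEC?

This work answers both questions affirmatively. The only assumption is
that learning parity with noise (LPN) is hard for polynomial-size
circuits when the number of errors is a small power of the length. We
show that the computational secrecy capacity of any pair of discrete
memoryless channels is the Shannon capacity of the main channel, unless
that channel is a degraded version of Eve's, in which case it is zero.
The sender, Alice, publishes random parity checks of a vector, and Bob
recovers the vector by Gaussian elimination. It yields a short key,
which protects a polar-coded payload. To the best of our knowledge, this
is the first wiretap code for a less noisy eavesdropper that is proved
secure from a standard assumption without obfuscation. We then extend
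the result to the block fading setting of~\cite{KE}.

Several ingredients are known. Reconciliation by random hashing goes
back to~\cite{BBR}. Hiding a key behind noisy linear equations appears
in the computational fuzzy extractors of~\cite{FMR}, and in~\cite{Herder}
a party who knows which equations are reliable solves them by
elimination. The characterization that we prove was formulated
in~\cite{IKLS}, together with the goal of a code that does not depend on
Eve and the use of a short key to reach capacity. The new part is a way
to give Bob a set of reliable equations, and to deny Eve one, when Eve
has more information than Bob about every variable that Alice can
choose. It consists of Lemmas~\ref{lem:sets}--\ref{lem:oneway}.

\section{Notations}

Random variables are capital letters, alphabets are calligraphic
letters, and $x^\ell=(x_1,\dots,x_\ell)$. Rates and the Shannon capacity
$C(W)$ of a discrete memoryless channel (DMC) $W$ are in bits. Entropies
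are in nats. For a finite set $\Ac$, the space $\F^{\Ac}$ has
coordinates indexed by $\Ac$.

A function of $\lambda$ is \emph{negligible} if it is
$\lambda^{-\omega(1)}$. An \emph{efficient} algorithm is a family of
randomized Boolean circuits of polynomial size, which may depend on the
channel laws. We write $P\approx P'$ if every efficient algorithm
distinguishes $P$ from $P'$ with negligible advantage. Circuits sample
from fixed finite distributions with exponentially small error, which we
suppress.

\section{Polar Codes and Noisy Parities}

The payload will be carried by Ar{\i}kan's polar codes~\cite{Arikan}, in
their form for arbitrary channels.

\begin{theorem}[\cite{STA}]\label{thm:polar}
Let $W$ be a DMC, $R<C(W)$ and $\beta<\frac12$. For every large power of
two $N$ there is a polar code of length $N$ with $\lfloor NR\rfloor$
message bits and average error probability at most $2^{-N^\beta}$.
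Encoding and decoding take $O(N\log N)$ arithmetic operations, and in
particular are efficient.
\end{theorem}

We use LPN~\cite{BFKL} in its search form for parity checks, also known
as syndrome decoding.

\begin{assumption}[Low-noise LPN]\label{as:lpn}
For every $\delta\in(0,1)$ the following holds. Let $H$ be uniform in
$\F^{n\times 2n}$, and let $\xi\in\F^{2n}$ have independent
Bernoulli$(n^{\delta-1})$ entries. Every efficient algorithm computes
$\xi$ from $(H,H\xi)$ with probability negligible in $n$.
\end{assumption}

The best known attacks take time $2^{\Theta(n^\delta)}$. The assumption
becomes stronger as $\delta$ decreases. The case $\delta=\frac12$ is the
regime of~\cite{Alekhnovich}. Noise of weight a small power of the length
is used in~\cite{BCGI}, and the still lower noise rate $(\log^2n)/n$
in~\cite{BLSV}. Two standard tools turn hardness of this kind into
secrecy.

\begin{lemma}[Goldreich and Levin~\cite{GL}]\label{lem:GL}
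Let $(w,V)$ be jointly distributed bit strings of polynomial length.
Suppose that every efficient algorithm computes $w$ from $V$ with
negligible probability. Let the vector $\rho$ and the bit $U$ be uniform
and independent of each other and of $(w,V)$. Then
$(V,\rho,\langle\rho,w\rangle)\approx(V,\rho,U)$.
\end{lemma}

\begin{lemma}[\cite{HILL}]\label{lem:PRG}
If one-way functions exist, there is a constant $C_1$ with the following
property. For every $N$ polynomial in $\lambda$ there is a map
$\Gen:\{0,1\}^\lambda\to\{0,1\}^N$, of circuit size $N\lambda^{C_1}$,
whose output on a uniform input is indistinguishable from uniform.
\end{lemma}

Assumption~\ref{as:lpn}, for any one $\delta$, supplies a one-way
function. It is $(H,\xi)\mapsto(H,H\xi)$, restricted to $\xi$ of weight
at most $4n^\delta$. Indeed, except with negligible probability, $\xi$
has such a weight and is the only such vector with its syndrome.

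\section{Secure Transmission over Wiretap Channel}

Consider a main channel $W_m:\Xc\to\Yc$ and an eavesdropper channel
$W_e:\Xc\to\Zc$. Both are DMCs with finite alphabets, and we take
$\Yc=\{1,\dots,q\}$. We write $W_m\preceq W_e$ if $W_m$ is a degraded
version of $W_e$, that is, if some channel $W_d$ satisfies
\[
W_m(y|x)=\sum_{z}W_e(z|x)W_d(y|z)\quad\text{for all }x,y.
\]
A \emph{code} of rate $R$ consists, for each large $N$, of an efficient
encoder from $\lfloor NR\rfloor$ message bits to $\Xc^N$ and an
efficient decoder. Alice and Bob share no randomness and have no other
channel, and Eve knows the code. The code is \emph{reliable} if its error
probability for a uniform message is negligible in $N$. It is
\emph{secure against} $W_e$ if, for every sequence of pairs of messages,
Eve's outputs $Z^N$ under the two messages are indistinguishable in the
sense of $\approx$.

\begin{theorem}\label{thm:main}
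Suppose that Assumption~\ref{as:lpn} holds. For every DMC $W_m$, every
$0<R<C(W_m)$ and every $\eta>0$, there is a reliable code of rate $R$,
with encoder and decoder of size $O(N^{1+\eta})$, that is secure against
every DMC $W_e$ with $W_m\not\preceq W_e$. If $W_m\preceq W_e$, then no
reliable code of positive rate is secure against $W_e$.
\end{theorem}

We prepare the proof in four steps. A failure of degradation gives a
decision problem in which Bob does better than Eve. This gives a random
set that is easier for Bob to cover than for Eve. Products of these sets
give a vector that only Bob can confine to a small subspace. Finally,
parity checks of such vectors hide them from Eve under LPN.

In what follows $X$ is uniform on $\Xc$, and $Y$ and $Z$ are the outputs
of $W_m$ and $W_e$.

\begin{definition}
A \emph{test} is a pair $(v,d)$, where $v$ is a positive integer and
$d:\Xc\times\Yc\to\{0,\frac1v,\dots,1\}$. It \emph{separates} $W_e$ if
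\begin{equation}\label{eq:sep}
\E\Big[\min_{j\in\Yc}\E[d(X,j)\,|\,Z]\Big]\ \ge\ \E\,d(X,Y)+\frac1v .
\end{equation}
\end{definition}

The first step is a form of Blackwell's theorem~\cite{Blackwell}.

\begin{lemma}\label{lem:blackwell}
If $W_m\not\preceq W_e$, then some test separates $W_e$.
\end{lemma}

\begin{proof}
The channels to $\Yc$ obtained by degrading $W_e$ form a compact convex
set that does not contain $W_m$. A separating hyperplane gives a real
function $d$ for which $\E\,d(X,Y)$ is smaller, by some $\gamma>0$, than
the minimum of $\E\,d(X,\hat Y)$ over all $\hat Y$ generated from $Z$.
This minimum is the left side of \eqref{eq:sep}. After an affine change
we may assume $0\le d\le1$. Take $v\ge2/\gamma$ and round $d$ down to
multiples of $1/v$. The gap decreases by at most $1/v$.
\end{proof}

Fix a test $(v,d)$, and put
\[
u=\frac1{2qv},\qquad t=1+u,\qquad L=32qv^2 .
\]
Let $\Bc$ be a disjoint union of \emph{parts}
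$\Bc_0,\Bc_1,\dots,\Bc_q$, which we view as the nodes of a path. The end
parts $\Bc_0$ and $\Bc_q$ have $L$ points each, and every other part has
one point. Give the parts the masses
\[
\mu_0=Lt,\qquad \mu_1=\dots=\mu_{q-1}=1,\qquad \mu_q=L,
\]
and let $\Gamma=\sum_j\mu_j$. Given $X=x$, Alice privately draws a set
$S\subseteq\Bc$ as follows, with $j$ ranging over $1,\dots,q$:
\begin{equation}\label{eq:S}
S=\begin{cases}
\Bc_{j-1}\cup\Bc_j & \text{w.p. } d(x,j)/\Gamma,\\
\Bc_{j-1} & \text{w.p. } (\mu_{j-1}-d(x,j))/\Gamma,\\
\Bc_q & \text{w.p. } \mu_q/\Gamma .
\end{cases}
\end{equation}
We call $\Bc_{j-1}\cup\Bc_j$ the $j$th \emph{edge}.

To each output $y$ of Bob we attach a distribution $\sigma_y$ on $\Bc$.
Let $\Bc_{<y}=\Bc_0\cup\dots\cup\Bc_{y-1}$ and $\Gamma_y=\Gamma+(y-1)u$.
Set $\sigma_y(b)=t/\Gamma_y$ for $b\in\Bc_{<y}$, and
$\sigma_y(b)=1/\Gamma_y$ otherwise. Bob's loss is the worst logarithmic
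loss over the set $S$,
\[
c(y,S)=\max_{b\in S}\ln\frac1{\sigma_y(b)},\qquad h=\E\,c(Y,S).
\]
Note that $0\le c\le\ln(2|\Bc|)$, and that none of these objects depends
on $W_e$. The next lemma says that Eve cannot match the loss $h$. The
idea is that the cost of her best decision is the minimum cut of the
path, and hence the amount of probability that can flow along it.

\begin{lemma}\label{lem:sets}
Let $g=1/(16qv^2\Gamma)$. If the test separates $W_e$, there is a random
point $B\in S$, generated from $(S,Z)$, such that $H(B|Z)\ge h+g$.
\end{lemma}

\begin{proof}
Put $h_0=\ln\Gamma-(Lt\ln t)/\Gamma$. We first bound $h$. By
\eqref{eq:S},
\[
\Pr\{S\subseteq\Bc_{<y}\,|\,X=x\}=\frac{Lt+y-1-d(x,y)}{\Gamma}.
\]
On this event $c(y,S)=\ln\Gamma_y-\ln t$, and otherwise
$c(y,S)=\ln\Gamma_y$. Also $\ln\Gamma_y\le\ln\Gamma+(y-1)u/\Gamma$. Since
$S$ and $Y$ are independent given $X$, we get
\begin{equation}\label{eq:bob}
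\Gamma(h-h_0)\le q(u-\ln t)+\ln t\cdot\E\,d(X,Y).
\end{equation}

Now fix $Z=z$. Let $d_j=\E[d(X,j)|Z=z]$ and $f=\min_jd_j\in[0,1]$. If $S$
is a single part, select that part. If $S$ is the $j$th edge, select
$\Bc_j$ with probability $f/d_j$ and $\Bc_{j-1}$ otherwise. (When
$d_j=0$ this edge does not occur.) Let $B$ be uniform in the selected
part. Had every edge selected its left part, part $j$ would have
probability $\mu_j/\Gamma$. Our rule moves probability $f/\Gamma$ across
each edge to the right. So the middle parts keep probability $1/\Gamma$,
and the end parts have $(Lt-f)/\Gamma$ and $(L+f)/\Gamma$. Hence
$H(B|Z=z)=\ln\Gamma-\Phi/\Gamma$, where
\begin{align*}
\Phi&=(Lt-f)\ln\Big(t-\frac fL\Big)+(L+f)\ln\Big(1+\frac fL\Big)\\
&\le(Lt-f)\Big(\ln t-\frac f{Lt}\Big)+(L+f)\frac fL\\
&\le Lt\ln t-f\ln t+\frac2L .
\end{align*}
That is, $\Gamma(H(B|Z=z)-h_0)\ge f\ln t-2/L$. Averaging over $z$, we
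obtain
\begin{align*}
\Gamma\big(H(B|Z)-h\big)
&\stackrel{(a)}{\ge}\frac{\ln t}{v}-\frac2L-q(u-\ln t)\\
&\stackrel{(b)}{\ge}\frac u{2v}-\frac2L-\frac{qu^2}2
=\frac1{16qv^2},
\end{align*}
where (a) follows from \eqref{eq:sep} and \eqref{eq:bob}, and (b) from
$\ln t\ge u-u^2/2\ge u/2$.
\end{proof}

We now pass to blocks. For a security parameter $\lambda$, define
\begin{align*}
\ell&=\Big\lfloor\frac{\ln\lambda}{\ln|\Bc|}\Big\rfloor, &
r&=\big\lfloor\exp(\ell(h+g/3))\big\rfloor,\\
\kappa&=\frac{2g^2}{9\ln^2(2|\Bc|)}, &
T&=\big\lfloor\tfrac12\exp(\kappa\ell)\big\rfloor ,
\end{align*}
and let $k=|\Bc|^\ell$ and $n=2Tr$. Then $k\le\lambda$,
$1\le r\le(3|\Bc|)^\ell\le\lambda^2$, $T\le\lambda$ and
$n\le2\lambda^3$. For a fixed test and all large $\lambda$,
\begin{equation}\label{eq:delta}
T\ge\lambda^{7\delta},\qquad\text{where }\
\delta=\frac{\kappa}{14\ln|\Bc|}.
\end{equation}

A \emph{segment} is the following experiment. Alice sends $\ell$
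independent uniform symbols $X^\ell$, and draws the sets
$S_1,\dots,S_\ell$ independently by \eqref{eq:S}. She then draws a vector
$w\in\F^{\Bc^\ell}$ that is uniform on the coordinates in
$\Sc=S_1\times\dots\times S_\ell$ and zero elsewhere. Bob forms the set
of coordinates
\[
\Ac(Y^\ell)=\Big\{b^\ell:\ \sum_{i=1}^\ell\ln\frac1{\sigma_{Y_i}(b_i)}
\le\ell\Big(h+\frac g3\Big)\Big\}.
\]

\begin{lemma}\label{lem:subspace}
(i) The set $\Ac(Y^\ell)$ has at most $r$ elements, and it contains the
support of $w$ with probability at least $1-\exp(-\kappa\ell)$.

(ii) Suppose that the test separates $W_e$, and let $\lambda$ be large.
Let $\Lambda$ be any affine subspace of dimension at most $24r$ that is
generated from $Z^\ell$ and independent randomness. Then
$\Pr\{w\in\Lambda\}\le\frac23$.
\end{lemma}

\begin{proof}
(i) Every element of $\Ac(Y^\ell)$ has probability at least
$\exp(-\ell(h+g/3))$ under $\prod_i\sigma_{Y_i}$, which bounds the size.
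Since $\Sc$ is a product set, it lies in $\Ac(Y^\ell)$ exactly when
$\sum_ic(Y_i,S_i)\le\ell(h+g/3)$. The summands are i.i.d.\ with mean $h$
and lie in $[0,\ln(2|\Bc|)]$. Hoeffding's inequality gives the claim.

(ii) Let $I$ be the set of coordinates $b$ whose unit vector
$\mathbf 1_b$ is parallel to $\Lambda$. Then $|I|\le24r$. Condition on
$\Sc$ and $\Lambda$, and suppose that some $b\in\Sc$ is not in $I$. The
law of $w$ is invariant under adding $\mathbf 1_b$, and $w$ and
$w+\mathbf 1_b$ are never both in $\Lambda$. Therefore
\[
\Pr\{w\in\Lambda\}\le\tfrac12+\Pr\{\Sc\subseteq I\}.
\]
Generate $B_i\in S_i$ from $(S_i,Z_i)$ as in Lemma~\ref{lem:sets}, with
fresh randomness. The pairs $(B_i,Z_i)$ are i.i.d., and
$\Sc\subseteq I$ implies $B^\ell\in I$. Given $Z^\ell$, the set $I$ is
independent of $B^\ell$. With $\theta=\exp(-\ell(h+2g/3))$, we get
\[
\Pr\{B^\ell\in I\}\le\Pr\{p(B^\ell|Z^\ell)>\theta\}+24r\theta .
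\]
The first term tends to zero by the law of large numbers, because
$H(B|Z)\ge h+g$. The second is at most $24\exp(-\ell g/3)$. Neither bound
depends on $\Lambda$.
\end{proof}

A \emph{trial} consists of $T$ independent segments. Let
$\bar w\in\F^{Tk}$ be the concatenation of their vectors, and let
$\bar Z$ be all of Eve's outputs. Alice draws a uniform matrix
$G\in\F^{n\times Tk}$ and will publish $G$ and $G\bar w$. The vector
$\bar w$ is far from Bernoulli noise, and Eve knows a good deal about it.
Nevertheless, she can find it only by solving LPN.

\begin{lemma}\label{lem:oneway}
Suppose that the test separates $W_e$, and that Assumption~\ref{as:lpn}
holds for the $\delta$ in \eqref{eq:delta}. Then every efficient
algorithm computes $\bar w$ from $(\bar Z,G,G\bar w)$ with negligible
probability.
\end{lemma}

\begin{proof}
Let an efficient algorithm $F$ succeed with probability $\varepsilon$.
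Put $J=24r=12n/T$ and $\tau=n^{\delta-1}$, and consider the following
experiment.

$1$) For each $i\le T$ independently, draw $\bar z_i$ from the law of
$Z^\ell$. Then draw $w_{i,0},\dots,w_{i,J}$ independently from the law of
$w$ given $Z^\ell=\bar z_i$. For $1\le j\le J$, let $a_{ij}\in\F^{Tk}$
equal $w_{i,j}-w_{i,0}$ in the $i$th segment and zero in the others.

$2$) Independently, draw i.i.d.\ Bernoulli$(\tau)$ bits $\xi_{ij}$, for
$i\le T$ and $1\le j\le J$, and a uniform matrix $G$.

$3$) Run $F$ on $(\bar z_1,\dots,\bar z_T,G,Gw^*)$, where
\[
w^*=(w_{1,0},\dots,w_{T,0})+\sum_{i,j}\xi_{ij}a_{ij}.
\]

We first show that $F$ often returns $w^*$. Let $\Omega$ be the event
that, for each $i$, at most one of the bits $\xi_{ij}$ equals $1$. By
\eqref{eq:delta} and $n\le2\lambda^3$,
\[
\Pr\{\Omega^c\}\le\frac{T(J\tau)^2}2=\frac{72n^{2\delta}}T
\le144\lambda^{-\delta}\le\frac12
\]
for large $\lambda$. Fix any array $(\xi_{ij})$ in $\Omega$. Then the
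$i$th segment of $w^*$ equals $w_{i,j_i}$ for a fixed index
$j_i\in\{0,\dots,J\}$. So $(\bar z_1,\dots,\bar z_T,w^*,G)$ has exactly
the law of $(\bar Z,\bar w,G)$ in a trial. Hence $F$ returns $w^*$ with
probability at least $\varepsilon/2$.

Next we find many linearly independent $a_{ij}$. Call $(i,j)$ \emph{new}
if $w_{i,j}$ is outside the affine hull of $w_{i,0},\dots,w_{i,j-1}$.
The vectors $a_{ij}$ of the new pairs are linearly independent. The hull
has dimension less than $24r$ and is independent of $w_{i,j}$ given
$\bar z_i$. By Lemma~\ref{lem:subspace}(ii), each pair is thus new with
probability at least $\frac13$. The numbers of new pairs for different
$i$ are independent and lie in $[0,J]$. By Hoeffding's inequality, there
are at least $TJ/6=2n$ new pairs, except with probability $\exp(-T/18)$.

We can now solve an instance $(H,H\xi)$ of Assumption~\ref{as:lpn}.
Carry out step 1, which is efficient because the channel is memoryless.
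Give up if there are fewer than $2n$ new pairs. Otherwise let $\Ic$ be
the first $2n$ of them, and let $D\in\F^{Tk\times2n}$ have the columns
$a_{ij}$, $(i,j)\in\Ic$. Draw $G$ uniformly among the solutions of
$GD=H$. Draw the bits $\xi_{ij}$ for $(i,j)\notin\Ic$, and regard the
unknown entries of $\xi$ as the bits for $(i,j)\in\Ic$.

Since $D$ has full column rank, the linear map $G\mapsto GD$ is onto.
As $H$ is uniform, $G$ is uniform and independent of step 1 and of all
the bits $\xi_{ij}$. So this reproduces step 2 exactly. Moreover,
$w^*=w^\circ+D\xi$ for a vector $w^\circ$ that we know, and we can
compute
\[
Gw^*=Gw^\circ+H\xi .
\]
Run $F$. If it returns $w^*$, we obtain $D\xi$ and therefore $\xi$. The
success probability is at least $\varepsilon/2-\exp(-T/18)$. Both $T$ and
$n$ lie between $\lambda^{7\delta}$ and $2\lambda^3$, so $\varepsilon$ is
negligible in $\lambda$.
\end{proof}

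Alice does not know which test separates $W_e$, so she splits a key among
all the small tests.

\begin{lemma}\label{lem:key}
Suppose that Assumption~\ref{as:lpn} holds. There is an absolute constant
$C_0$ such that every $W_m$ with $C(W_m)>0$ has the following scheme for
large $\lambda$. With at most $\lambda^{C_0}$ channel uses and circuits
of size $\lambda^{C_0}$, Alice conveys a uniform key
$K\in\{0,1\}^\lambda$ to Bob with negligible error probability. For every
$W_e$ with $W_m\not\preceq W_e$, Eve's view $V$ satisfies
$(K,V)\approx(K',V)$, where $K'$ is uniform and independent of $V$.
\end{lemma}

\begin{proof}
We use all tests with $v\le\ln\ln\lambda$. For large $\lambda$ there are
at most $\lambda$ of them. They have $|\Bc|=O(v^2)$ and
$1/g=O(v^4)$, so $\kappa\ell$ is at least a constant times
$v^{-9}\ln\lambda$. In particular, each of them has $T\ge\ln^2\lambda$.

\textbf{Encoding:} Alice writes each bit of $K$ as the sum modulo $2$ of
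independent uniform \emph{shares}, one for each test. For each share $s$
she runs $\lambda$ independent trials of its test. In each trial she
draws a uniform $\rho\in\F^{Tk}$, and she publishes
\[
\big(G,\ G\bar w,\ \rho,\ s+\langle\rho,\bar w\rangle\big).
\]
To publish a bit, she repeats it $\lambda$ times over the channel, using
two inputs that have different output distributions under $W_m$. Bob
receives all published bits correctly except with exponentially small
probability.

\textbf{Decoding:} In a trial, Bob considers the vectors whose segments
are supported on his sets $\Ac(Y^\ell)$. They form a subspace $\Lambda_B$
of dimension at most $Tr$. He looks for $w'\in\Lambda_B$ with
$Gw'=G\bar w$ by Gaussian elimination. For each share he takes the first
trial that has a solution, and subtracts $\langle\rho,w'\rangle$ from its
last published bit.

The matrix $G$ is independent of $(\bar w,\Lambda_B)$. So a solution
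$w'\ne\bar w$ exists with probability at most
$2^{Tr-n}=2^{-Tr}\le2^{-\ln^2\lambda}$. By Lemma~\ref{lem:subspace}(i),
$\bar w\in\Lambda_B$ with probability at least
$1-T\exp(-\kappa\ell)\ge\frac12$. Thus all trials of a share lack a
solution with probability at most $2^{-\lambda}$. A union bound over the
at most $\lambda^3$ trials shows that the error probability is
negligible.

The table $y^\ell\mapsto\Ac(y^\ell)$ has at most
$q^\ell|\Bc|^\ell\le\lambda^2$ bits, and $G$ has at most $2\lambda^5$.
So the length and the circuit sizes are bounded by an absolute power of
$\lambda$.

\textbf{Security:} Let $W_m\not\preceq W_e$. By
Lemma~\ref{lem:blackwell}, a fixed test separates $W_e$, and it is in use
for all large $\lambda$. Give Eve all published bits without noise. By
Lemmas~\ref{lem:oneway} and~\ref{lem:GL}, in a trial of this test the bit
$\langle\rho,\bar w\rangle$ is indistinguishable from a uniform bit,
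given $(\bar Z,G,G\bar w,\rho)$. Replace these bits by independent
uniform bits, one trial at a time. Each replacement is
indistinguishable, even given $K$, because the key, the shares and the
other trials can be sampled efficiently. After $\lambda^2$ replacements
we reach a view $V'$ that does not depend on the shares of this test, and
is therefore independent of $K$. Hence $(K,V)\approx(K,V')$. The latter
pair has the law of $(K',V')$, and $(K',V')\approx(K',V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda=\lfloor N^\alpha\rfloor$ for a small constant $\alpha>0$,
let $N_0$ be the largest power of two not exceeding $\lambda$, and fix
$R<R'<C(W_m)$.

\textbf{Encoding:} Alice conveys a key $K$ by Lemma~\ref{lem:key}, in
$\lambda^{C_0}=o(N)$ channel uses. She cuts $M\oplus\Gen(K)$, where $M$
is the message, into pieces of $\lfloor N_0R'\rfloor$ bits, padding the
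last piece with random bits. She sends each piece with the polar code of
length $N_0$ from Theorem~\ref{thm:polar}. For large $N$ this takes at
most $N$ channel uses in total.

\textbf{Decoding:} Bob recovers $K$ and the pieces, and removes
$\Gen(K)$. For uniform $M$ each piece is uniform, so the polar codes add
at most $N2^{-N_0^\beta}$ to the error probability, which is negligible.
The circuits have size $N\lambda^{O(1)}$, which is $O(N^{1+\eta})$ for
small $\alpha$.

\textbf{Security:} For a fixed message, Eve's output can be generated
efficiently from $V$ and $M\oplus\Gen(K)$. Lemma~\ref{lem:key} lets us
replace $K$ by $K'$, and Lemma~\ref{lem:PRG} then lets us replace
$\Gen(K')$ by a uniform string. The resulting distribution does not
depend on $M$.

\textbf{Converse:} Let $W_m\preceq W_e$, and let a code of positive rate
have average error probability $P_e$. At least half of its messages have
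error probability at most $2P_e$. Choose two of them. Eve applies $W_d$
to each of her symbols and runs Bob's decoder. This distinguishes the two
messages with advantage at least $1-4P_e$.
\end{proof}

Define the computational secrecy capacity as the supremum of the rates of
reliable and secure codes. No reliable code has rate above $C(W_m)$, so
we obtain the following.

\begin{corollary}
Under Assumption~\ref{as:lpn}, the computational secrecy capacity is
$C(W_m)$ if $W_m\not\preceq W_e$, and zero otherwise. In particular, for
a BSC$(p)$ with $p<\frac12$ against a BEC$(\epsilon)$, it equals the
capacity of the BSC whenever $\epsilon>2p$.
\end{corollary}

We make three remarks.

1) Some hardness assumption is unavoidable. If Eve is less noisy, then
$I(M;Z^N)\ge I(M;Y^N)$ for every code~\cite{CK}, so an unbounded Eve
defeats it.

2) The edges in \eqref{eq:S} are essential. If $S$ always consisted of
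one part, then $B$ could be generated from $X$ alone, and a less noisy
Eve would have $H(B|Z)\le H(B|Y)\le h$. In Lemma~\ref{lem:sets}, the
choice of $B$ inside $S$ depends on $Z$. Alice cannot make this choice,
but she does not have to, because $w$ is random on all of $\Sc$ at once.

3) Security against one given $W_e$ uses Assumption~\ref{as:lpn} for only
one value of $\delta$, namely the one in \eqref{eq:delta} for a
separating test.

\section{Secure Transmission over Fading Wiretap Channels}

Consider $N$ fading blocks of $N$ channel uses each, with rates
normalized by $N^2$. Block $i$ is governed by a pair of DMCs
$(W_m^{(i)},W_e^{(i)})$. The pairs are i.i.d.\ copies of a random pair
$(W_m,W_e)$ that takes finitely many values. Alice and Bob know the law
of $W_m$, and they learn $W_m^{(i)}$ at the start of block $i$. Eve
learns both channels.

In~\cite{KE}, the two channels are ordered by degradation in each block,
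and the statistics of Eve's channel are known. For erasure channels the
scheme there gives a key of rate $\E[(C(W_m)-C(W_e))^+]$ that is secure
against an unbounded Eve. Against an efficient Eve, neither condition is
needed, and she may be less noisy than Bob in every block.

\begin{theorem}
Suppose that Assumption~\ref{as:lpn} holds, and let
$0<R<\E[C(W_m)]$. There is a reliable code of rate $R$, depending only on
the law of $W_m$, that is secure whenever
\begin{equation}\label{eq:fading}
\Pr\{W_m\not\preceq W_e\}>0 .
\end{equation}
If \eqref{eq:fading} fails, no reliable code of positive rate is secure.
\end{theorem}

\begin{proof}
Let $\lambda=\lfloor N^{1/C_0}\rfloor$, where we may assume $C_0\ge2$. In
each of the first $\lambda$ blocks with $C(W_m^{(i)})>0$, Alice conveys a
fresh key by Lemma~\ref{lem:key}, applied to $W_m^{(i)}$. Let $K$ be the
sum modulo $2$ of these keys. Fix $\epsilon>0$ with
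$R<\E[C(W_m)]-\epsilon$. Each later block carries the next
$\lfloor N(C(W_m^{(i)})-\epsilon)^+\rfloor$ bits of $M\oplus\Gen(K)$,
using polar codes as before. By Hoeffding's inequality these blocks have
room for $N^2R$ bits, except with exponentially small probability. So the
code is reliable.

Under \eqref{eq:fading}, except with probability exponentially small in
$\lambda$, one of the first $\lambda$ blocks has
$W_m^{(i)}\not\preceq W_e^{(i)}$. A channel of zero capacity is a
degraded version of every channel, so this block carries a key.
Condition on such a sequence of channels. By Lemma~\ref{lem:key}, the key
of this block can be replaced by an independent one, given Eve's view and
all the other keys. The loss is negligible uniformly over the sequences,
since there are finitely many channel pairs. Then $K$ is uniform and
independent of Eve's view of the first $\lambda$ blocks, and security
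follows as in Theorem~\ref{thm:main}.

If \eqref{eq:fading} fails, Eve can simulate Bob's output in every block,
and the converse of Theorem~\ref{thm:main} applies.
\end{proof}

If Alice has no channel state information and the coherence length is
fixed, one fading block is a single use of a DMC whose outputs include
the states known to the receivers. Theorem~\ref{thm:main} then applies
directly.

\section{Discussion}

We showed that, if LPN with low noise is hard, efficient secure
transmission at the capacity of the main channel is possible exactly when
Eve cannot simulate Bob. This covers all finite alphabets, needs no
obfuscation, and uses one code for all such eavesdroppers. The secrecy is
computational and conditional, and our assumption is not known to follow
from those behind~\cite{IJLSZ}. The result is also asymptotic. For a
margin $1/v$ in \eqref{eq:sep}, the exponent $\delta$ is of order
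$v^{-8}$ up to logarithms, so the construction as analyzed is not usable
at practical lengths. It remains open whether better random sets can make
it so, and whether the single case $\delta=\frac12$, or the mere
existence of one-way functions, is enough.

\end{document}
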